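\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand\ZZ{\mathbb Z}\newcommand\QQ{\mathbb Q}\newcommand\CC{\mathbb C}\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}\newcommand\cM{\mathcal M}\newcommand\cA{\mathcal A}\newcommand\cC{\mathcal C}
\newcommand\cU{\mathcal U}\newcommand\cS{\mathcal S}\newcommand\cR{\mathcal R}\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}\newcommand\fm{\mathfrak m}\newcommand\fa{\mathfrak a}\newcommand\fr{\mathfrak r}
\newcommand\bA{\mathbf A}\newcommand\bN{\mathbf N}\newcommand\be{\mathbf e}\newcommand\Iw{\mathrm{Iw}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\hgt}{ht}
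\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]\newtheorem{prop}[theo]{Proposition}\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Overconvergent forms for $U(3)$ and a multiplicity formula for Bloch--Kato Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a polarized Hecke character of weight $-1$ of an imaginary quadratic field $E$. When $L(\chi,s)$ has a zero of even order at the center, Hernandez used families of Picard modular forms to show that $H^1_f(E,\chi_p)\neq0$. We compute the dimension of this Selmer group: it is the multiplicity of Rogawski's non-tempered representation $\pi^n(\chi)$ in a space of overconvergent eigenforms for the definite group $U(3)$. This holds for every prime $p$, every infinity type and every rank. Over a CM field of degree $2d$ whose real subfield satisfies Leopoldt's conjecture, the multiplicity is $h^0(Q,\cO(d))$, where $Q$ is the quadric of Selmer classes of $p$-adic height zero.
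\end{abstract}
\maketitle

\section{Introduction}

Since Ribet's converse to Herbrand's theorem, congruences between automorphic forms have been a main source of classes in Selmer groups. In the form given to it by Bella\"iche--Chenevier and Skinner--Urban, the method puts a non-tempered form in a generically irreducible $p$-adic family and extracts a non-split extension. It uses only the existence of the form, and it returns a non-vanishing statement. The purpose of this article is to count the forms. For unitary groups in three variables, we show that the number of independent overconvergent eigenforms is the rank of the Selmer group.

Let $E$ be an imaginary quadratic field and $\chi$ an algebraic Hecke character of $E$ with $\chi^\perp:=(\chi^c)^{-1}=\chi|\cdot|^{-1}$. The center of $L(\chi,s)$ is $s=0$. If the order of vanishing there is even and positive, Rogawski attaches to $\chi$ a non-tempered cuspidal representation $\pi^n(\chi)$ of $U(2,1)$, with Galois representation $\chi_p\oplus1\oplus\chi_p^\perp$. Hernandez showed that it defines a point $x_0$ on the eigenvariety of Picard modular forms, and deduced the following.

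\begin{theo}[{\cite[Theorem 1.3]{Her1}}]\label{thHer}
Let $p$ be unramified in $E$, prime to the conductor of $\chi$, and odd if it is inert. If $\ord_{s=0}L(\chi,s)$ is even and positive, then $H^1_f(E,\chi_p)\neq0$.
\end{theo}

The odd case goes back to \cite{BC04}, and the hypotheses on $p$ were weakened in \cite{Her2}. With elliptic units, the implication $L(\chi,0)=0\Rightarrow H^1_f(E,\chi_p)\ne0$ was proved by Rubin \cite{Rub} for $p\nmid|\cO_E^\times|$ and by Burungale--Tian \cite{BT} for all $p$. For CM fields at ordinary primes see \cite{Hs,BHTY}. In higher rank, Bella\"iche and Chenevier \cite[Chapter 9]{BC09} bound the Selmer rank from below, when the sign is $-1$, by means of the tangent space of an eigenvariety.

As observed in \cite{Her1}, the point $x_0$ also appears for the definite group $U(3)$, where it is not classical. Let $S^\dagger(\chi)$ be the space of overconvergent forms for $U(3)$ which have the weight of $x_0$ and are eigenvectors, with the eigenvalues of $x_0$, for the unramified Hecke operators and the operators at $p$. The Hecke algebra at the remaining places acts on it. Let $m^\dagger(\chi)$ be the Jordan--H\"older multiplicity of $\pi^n(\chi)$ in this module (see \S\ref{ssweights}).

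\begin{theo}\label{thA}
Let $E$ be imaginary quadratic and let $p$ be any prime. If $\ord_{s=0}L(\chi,s)$ is even, then
\[\dim H^1_f(E,\chi_p)=m^\dagger(\chi).\]
The equality also holds when the order is odd, except if $H^1_f(E,\chi_p)$ is a line on which the $p$-adic height is not zero. In that case $m^\dagger(\chi)=0$.
\end{theo}

The singular infinity type is allowed. Thus the corank of the $p^\infty$-Selmer group of a CM elliptic curve over $\QQ$ of root number $+1$ is the dimension of an eigenspace of overconvergent forms, for every $p$.

Theorem \ref{thA} is the case $d=1$ of a result on CM fields. The $p$-adic height is a quadratic form on $H^1_f(E,\chi_p)$, defined in \S\ref{ssheight}. Let $Q$ be its scheme of zeros in the projective space of lines of $H^1_f(E,\chi_p)$.

\begin{theo}\label{thB}
Let $E$ be a CM field with maximal real subfield $F$ of degree $d$, and let $p$ be a prime at which Leopoldt's conjecture holds for $F$. Let $\chi$ be an algebraic Hecke character of $E$ with $\chi^\perp=\chi|\cdot|^{-1}$ and $L(\chi,0)=0$. Then the multiplicity space of $\pi^n(\chi)$ in $S^\dagger(\chi)$ is dual to $H^0(Q,\cO(d))$. In particular
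\[m^\dagger(\chi)=\dim H^0(Q,\cO(d)).\]
\end{theo}

By Brumer's theorem the hypothesis on $p$ is empty if $F$ is abelian over $\QQ$, for instance if $E$ is quadratic, quartic or cyclotomic.

Here is the idea of the proof. We add Taylor--Wiles variables to the eigenvariety at $x_0$. After a blow-up, the resulting space is a normal local complete intersection whose closed fiber lies in $Q$. To see that all of $Q$ occurs, we pass through a companion point, where the fiber is the whole projective space. The dual of the space of forms is a reflexive sheaf of rank one on the blow-up. The Shapovalov form shows that its square is $\cO(2d)$, and so it is $\cO(d)$.

Several ingredients are borrowed. The generalized matrix algebras, and the count of generators in Lemma \ref{lemgen}, come from \cite{BC09}. Patching with ultrafilters at a point of characteristic zero follows \cite{Sch,Pan,NT,Tho}; our parahoric levels are of the kind used in \cite{Tho}. The local equations at $p$ and the use of cycles to find companion points are modelled on \cite{BHS}. Manning \cite{Man} determined a patched module from its self-duality and a class group, for Shimura curves modulo $p$. Hellmann, Hernandez and Schraen \cite{HHS} used patching to compute multiplicities of $p$-adic eigenforms for $U(3)$ at irreducible points, where the answer is local at $p$. The equations ``alternating matrix times vector'' of Appendix \ref{appB} are those of Huneke--Ulrich \cite{HU}.

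We do not know how to remove Leopoldt's conjecture from Theorem \ref{thB}. We also do not compare $m^\dagger(\chi)$ with the order of vanishing of $L(\chi,s)$. In the even case, Theorem \ref{thA} makes the Bloch--Kato conjecture on the rank equivalent to $\ord_{s=0}L(\chi,s)=m^\dagger(\chi)$.

\section{Unitary datum}

\subsection{Global datum}
Let $E,F,d,p$ be as in Theorem \ref{thB}, let $\chi$ be polarized as above, and let $c$ be a complex conjugation. The hypothesis $L(\chi,0)=0$ enters only through Lemma \ref{lemexist}. Fix $\CC\simeq\overline\QQ_p$ and a large finite extension $K/\QQ_p$, with integers $\cO_K$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We write $\chi$ for $\chi_p$, so that $\chi\chi^c=\epsilon$, and we put
\[(\chi_1,\chi_2,\chi_3)=(\chi,1,\chi^\perp),\qquad H=H^1_f(E,\chi),\qquad n=\dim H.\]
There is a CM type $\Sigma\subset\Hom(E,K)$ such that $\chi$ has weights $-a_\tau$ at $\tau\in\Sigma$ and $a_\tau-1$ at $\bar\tau$, with $a_\tau\geq1$. Fix $\tau_0\in\Sigma$. Let $S$ be a finite set of finite places of $F$ containing those above $p$, those where $E$ or $\chi$ ramifies, and at least one place not above $p$. We use Leopoldt's conjecture in two equivalent forms:
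\begin{equation}\label{leo}
(\log_\tau)_{\tau\in\Sigma\setminus\{\tau_0\}}:\cO_E^\times\otimes K\xrightarrow{\ \sim\ }K^{d-1},\qquad H^1(G_{F,S},K)=K\log\epsilon .
\end{equation}
The characters $\theta=\chi\epsilon^i$ have odd weight. Hence $H^0(E_v,\theta)=H^2(E_v,\theta)=0$ for all finite $v$, and $H^1(E_v,\theta)=0$ for $v\nmid p$.

Let $G$ be the definite unitary group in three variables for $E/F$ and $G^*$ the quasi-split one. At each finite place we identify both with the unitary group of the antidiagonal matrix $J$ with entries $1$. An automorphic representation $\pi$ of $G$, or a cohomological cuspidal one of $G^*$, has a de Rham Galois representation $\rho_\pi\simeq\rho_\pi^\perp$. At each finite place it matches the parameter of $\pi_v$ up to semisimplification, and it has no monodromy if this parameter has none \cite{Ro90,Car}. The multiplicity of $\pi$ is one. If $\rho_\pi$ is irreducible then $\pi$ is stable, and $\pi_f$ occurs for $G$ with the same infinitesimal character \cite[Chapters 13, 14]{Ro90}.

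\subsection{The endoscopic representation}\label{ssrog}
We recall the following from \cite{Ro90,Ro92,GR}. The local Arthur packets of $\chi$ consist of a non-tempered representation $\pi_v^n$ and, if $v$ does not split, of a tempered one $\pi_v^s$. If the sign of $\chi$ is $+1$ and $L(\chi,0)=0$, then $\bigotimes_v\pi^n_v$ is cuspidal on $G^*$. If the sign is $-1$, the product with $\pi^s_v$ at $\tau_0$ and $\pi^n_v$ elsewhere is cuspidal. At a real place each of $\pi^n_v,\pi^s_v$ is holomorphic for one of the two complex structures, and $\pi^s_v$ is a discrete series or a limit of discrete series.

\subsection{Types at the ramified places}\label{sstypes}
Fix a small neat level $K^p$, hyperspecial outside $S$ and stable under transposition. Let $\mathcal H$ be its Hecke algebra at the places of $S$ prime to $p$, and let $\pi^n$ also denote the simple $\mathcal H$-module defined by the $\pi_v^n$.

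\begin{lemm}
There is $f\in\mathcal H$ which acts on $\pi^n$ as a projector of rank one, and which kills every irreducible representation that lies outside the Bernstein block of $\pi^n$ or has monodromy.
\end{lemm}
\begin{proof}
We may consider one place $v$. The representations of the block with monodromy are finitely many discrete series if $v$ does not split, and the subquotients of the $\mathrm{St}_2(\alpha)\times\beta$ if it splits. None is $\pi^n_v$. The Hecke algebra is finite over its center, so the common annihilator of these representations in the block does not kill $\pi_v^n$. Being a two-sided ideal, it maps onto the algebra of linear endomorphisms of this simple module.
\end{proof}

On an $\mathcal H$-module $V$ of finite dimension, let $\be$ be the projector onto the generalized eigenspace where $f$ acts by $1$ and the center acts as on $\pi^n$. The principal series containing $\pi^n_v$ has length two and its other constituent has monodromy. So $\dim\be V$ is the multiplicity of $\pi^n$ in $V$, and we call $\be V$ the multiplicity space. In an analytic family, $\be$ denotes the projector for the nearby eigenvalues. It has rank one on the nearby principal series.

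\section{Induction and overconvergent forms}

\subsection{Weights and eigenvalues}\label{ssweights}
We use the construction of \cite{Ch04}, \cite[\S7.3]{BC09} and \cite{Loe}. Embed $G(F\otimes\QQ_p)$ in $\GL_3(K)^\Sigma$. Let $\mathsf T_0$ and $\mathsf N_0$ be its integral diagonal and upper unipotent subgroups. Put $u=\mathrm{diag}(p,1,p^{-1})$ and, for a large integer $l$,
\[g^\dagger=u^{-l}\,{}^tg\,u^l,\qquad \Iw=\mathsf N_0^\dagger\mathsf T_0\mathsf N_0 .\]
Let $\lambda$ be a character of $\mathsf T_0$ close to a fixed locally algebraic one. Let $\cC_\lambda$ be the analytic induction of $\lambda$ from $\mathsf N_0^\dagger\mathsf T_0$ to $\Iw$. It is a Tate algebra in the $3d$ coordinates of $\mathsf N_0$, and its polynomials form a dual Verma module. Diagonal elements contracting $\mathsf N_0$ act by conjugating the variable. Overconvergent forms are the algebraic automorphic forms of level $K^p\Iw$ with values in $\cC_\lambda$, and the operator $U$ attached to $u$ is compact on them.

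A system of eigenvalues of finite slope is given by a pseudocharacter $T$ of $G_{E,S}$ and three characters $\delta_1,\delta_2,\delta_3=\delta_1^\perp$ of $(E\otimes\QQ_p)^\times$. These encode $\lambda$ and the eigenvalues at $p$, and vary analytically. Let $h_{i,\tau}$ be the $\tau$-weight of $\delta_i$. At a classical point, $h_{1,\tau}<h_{2,\tau}<h_{3,\tau}$ are the Hodge--Tate weights, and the smooth parts $\delta_i^{sm}$ are the constituents of the Weil--Deligne representations above $p$.

The points we need have $T=\chi_1+\chi_2+\chi_3$ and locally algebraic $\delta_i$ with $\delta_i^{sm}=\chi_{4-i}^{sm}$. They are determined by their weights $h_\tau=(h_{1,\tau},h_{2,\tau},h_{3,\tau})$:
\begin{itemize}
\item at $x_0$, $h_\tau=(1-a_\tau,-a_\tau,0)$ for all $\tau\in\Sigma$;
\item $x_1$ differs from $x_0$ only at $\tau_0$, where $h_{\tau_0}=(-a_{\tau_0},1-a_{\tau_0},0)$;
\item $y_\tau$ differs from $x_0$ only at $\tau$, where $h_\tau=(1-a_\tau,0,-a_\tau)$.
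\end{itemize}
The point $x_0$ is the one of \cite[\S\S10.3, 10.5, 11.1]{Her1}, and $S^\dagger(\chi)$ is its eigenspace.

At such a point $x$, put $\eta_{i,\tau}=h_{i,\tau}-h_{i,\tau}(x)$. Complete the module of families of forms at $x$, apply $\be$, and let $\cM_x$ be the dual. It is finite free over $K[[\eta]]$. If $\fm$ is the maximal ideal of the Hecke algebra at $x_0$, then
\begin{equation}\label{eqdual}
\be S^\dagger(\chi)=(\cM_{x_0}/\fm\cM_{x_0})^* .
\end{equation}

\subsection{Walls}
If $i<j$ and $h_{j,\tau}(x)>h_{i,\tau}(x)$, we call the divisor $s=\eta_{j,\tau}-\eta_{i,\tau}=0$ a wall through $x$. It is simple if $j=i+1$. Let $x'$ be the point obtained by exchanging these two weights and keeping the smooth parts. Along the wall, the inclusion of Verma modules gives an equivariant differential operator $\partial:\cC_\lambda\to\cC_{\lambda'}$, which is surjective on polynomials. For a simple wall, define $\cM_x^{par}$ as we defined $\cM_x$, with coefficients $\ker\partial$.

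\begin{prop}\label{propwall}
For a simple wall there is a Hecke equivariant exact sequence of free $K[[\eta]]/s$-modules
\[0\to\cM_{x'}/s\to\cM_x/s\to\cM_x^{par}\to0 .\]
The modules $\cM_x$ and $\cM^{par}_x$ have length one at the generic points of their supports.
\end{prop}
\begin{proof}
The map induced by $\partial$ on forms has dense image. So it is onto on the generalized eigenspaces of finite slope, which have finite dimension. This gives the sequence.

In dominant integral weight, $u$ acts on the quotient of $\cC_\lambda$ by the algebraic representation with norm at most $p^{-k}$, where $k$ is the least of the gaps $h_{i+1,\tau}-h_{i,\tau}$. For $\ker\partial$, the gap fixed by the wall may be omitted. Hence the points whose whole generalized eigenspace is classical accumulate at $x$ in both supports.

At such a point close to $x$ the $\delta_i^{sm}$ are pairwise distinct at each place. Otherwise some $\delta_i/\delta_j$ would be algebraic, with exponents of the same sign and bounded slope. It would then lie in a finite set, which does not contain its value at $x$. So $\delta$ occurs in the Jacquet module of at most one irreducible representation, and only once. By \S\ref{sstypes} and multiplicity one, the generalized eigenspace is a line.
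\end{proof}

\subsection{Duality}
\begin{prop}\label{proppair}
There is a $K[[\eta]]$-bilinear form on $\cM_x$ for which the Hecke operators are self-adjoint. Modulo the equation $s$ of a simple wall, it vanishes on $\cM_{x'}/s\times\cM_x/s$. Its discriminant is, up to a unit, the product over all walls through $x$ of $s^{\rank\cM_{x'}}$.
\end{prop}
\begin{proof}
Let $\vartheta$ be the $F$-automorphism of $G$ given by conjugation in an orthogonal basis. At each finite place, $g\mapsto\vartheta(g)^{-1}$ is transposition up to an inner automorphism. So there is $\omega\in G(\mathbb A_f)$ such that $g^\dagger=\omega\vartheta(g)^{-1}\omega^{-1}$ extends our anti-involution at $p$, preserves $K^p$, and fixes the spherical double cosets. It fixes the class of $\pi^n$ \cite[Chapter 4]{MVW}. Therefore $\be^\dagger$ is conjugate to $\be$ in the completion of $\mathcal H$, and we identify their images.

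Put $\Delta(\bar ntn')=\lambda(t)$ on $\Iw=\mathsf N_0^\dagger\mathsf T_0\mathsf N_0$. The kernel $\Delta(gg'^\dagger)$ defines a symmetric form on $\cC_\lambda^*$. For this form the adjoint of $k\in\Iw$ is $k^\dagger$, and the contracting diagonal elements are self-adjoint. The dual of the space of forms is the space of forms with values in $\cC^*_\lambda$. Pair the value of one such form at $g$ with the value of another at $\vartheta(g)\omega^{-1}$, and sum over $G(F)\backslash G(\mathbb A_f)/K^p\Iw$. The Hecke operators are self-adjoint for the resulting pairing, which we restrict to $\cM_x$.

On the Verma module inside $\cC_\lambda^*$ our form is the Shapovalov form, up to a non-zero scalar on each weight space. We apply Shapovalov's determinant formula \cite{Sha}. If no difference $h_{j,\tau}-h_{i,\tau}$ with $i<j$ is a positive integer, the form is non-degenerate on each weight space, hence on $\cC_\lambda^*$ and on the fibers of $\cM_x$. So the discriminant vanishes only on walls.

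Now let $\lambda$ lie on one wall, the other differences being non-integral. The radical is the simple Verma submodule of weight $\lambda'$. The derivative of the form across the wall, restricted to this radical, is a non-zero multiple of the Shapovalov form of $\lambda'$. The map $\cC_\lambda/\ker\partial\to\cC_{\lambda'}$ is injective with dense image, so it is bijective on forms of finite slope. Hence the radical of the fiber of $\cM_x$ is the fiber of $\cM_{x'}$, and the derivative of the pairing is non-degenerate on it. This gives the order of vanishing.
\end{proof}

\section{Graded deformations}

\subsection{Auxiliary places}\label{ssaux}
Let $\cG$ be the set of $g\in G_{E,S}$ with $\chi(g)\neq1$ which fix the $p$-power roots of all $S$-units of $E$. In particular $\epsilon(g)=1$. This set is not empty, since otherwise a power of $\chi$ would factor through $\mathrm{Gal}(E(\mu_{p^\infty})/E)$, whereas $-a_\tau\neq a_\tau-1$. Let $g_1,\dots,g_r\in\cG$; they will be chosen in \S\ref{sschoice}.

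For each $k\geq1$ choose distinct places $q_{1,k},\dots,q_{r,k}$ of $F$, split in $E$ and of norm $\equiv1\bmod p^k$, whose Frobenius elements tend to $g_1,\dots,g_r$. Let $E_1$ be the field cut out by the reductions of $\chi$ and $\chi^c$. Let $\Gamma_k$ be the Galois group over $F$ of the maximal pro-$p$ extension of $E_1$ unramified outside $S$ and the $q_{j,k}$, and define $\Gamma_0$ with $S$ alone. The number of generators of $\Gamma_k$ is bounded.

Let $\Phi$ be the free profinite product of $\{1,c\}$, of the $G_{F_v}$ for $v\in S$, and of a free profinite group on finitely many generators, among them $\phi_j,\sigma_j$ for $1\le j\le r$. Choose surjections $\Phi\to\Gamma_k$ which are the natural maps on the first factors. We send $\phi_j$ to a Frobenius at $q_{j,k}$, and $\sigma_j$ to the generator of tame inertia attached to a fixed basis of $\ZZ_p(1)$. Fix a non-principal ultrafilter on the integers; ``almost all $k$'' refers to it.

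Let $\Gamma$ be the inverse limit of the finite quotients of $\Phi$ which factor through $\Gamma_k$ for almost all $k$. In $\Gamma$ the elements $\phi_j$ and $\sigma_j$ commute. The quotient by the $\sigma_j$ is $\Gamma_0$, and $\phi_j$ maps to $g_j$. Let $\Phi_E$ and $\Gamma_E$ be the subgroups of index two attached to $E$.

For a $2$-cocycle $\kappa$ of $\Gamma_E$ with values in $K(1)$, put $\inv_j\kappa=\kappa(\sigma_j,\phi_j)-\kappa(\phi_j,\sigma_j)$. Define $\inv_j^c\kappa$ in the same way with the pair $(c\sigma_j^{-1}c,c\phi_jc)$. Reducing modulo a power of $p$, inflating to $\Gamma_k$ and using the reciprocity law, we get
\begin{equation}\label{rec}
\sum_{v\mid S}\inv_v\kappa=\pm\sum_j(\inv_j\kappa+\inv_j^c\kappa).
\end{equation}

\subsection{Generators}
Fix $g_0\in\Gamma_E$ with $\epsilon(g_0)\neq1$ and put $\gamma_0=g_0-cg_0^{-1}c\in K[\Gamma_E]$. The three numbers $\chi_i(\gamma_0)$ are distinct. We write $\cR(\delta)$ for the $(\varphi,\Gamma)$-module of rank one attached to a character $\delta$.

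\begin{defi}\label{defgr}
A graded deformation is a $\ZZ$-graded local Artinian $K$-algebra $B$ with residue field $K$, together with a continuous lift $\rho:\Gamma_E\to\GL_3(B)$ of $\chi_1\oplus\chi_2\oplus\chi_3$, a lift $\delta_1$ of $\delta_1(x_1)$ to $B_0$, and nilpotents $t_1,\dots,t_r\in B_0$. These data must generate $B$ and satisfy:
\begin{enumerate}
\item[(D1)] $\rho_{ij}$ has degree $j-i$, and $\rho(\gamma_0)$ is diagonal.
\item[(D2)] $\rho(cg^{-1}c)=J\,{}^t\rho(g)J$.
\item[(D3)] Inertia has finite image at the places of $S$ prime to $p$. Moreover $\rho(\sigma_j)=1+t_j\pr(\phi_j)$, where $\pr(\phi_j)$ is the projector of $\rho(\phi_j)$ for its eigenvalue lifting $1$. The same holds for the pair $(c\sigma_j^{-1}c,c\phi_jc)$.
\item[(D4)] For each place $v\mid p$ of $E$ there is a map $\cR(\delta_{1,v})\to D_{rig}(\rho|_{G_v})$ which is non-zero modulo the maximal ideal.
\end{enumerate}
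We put $\delta_3=\delta_1^\perp$ and $\delta_2=\det\rho/\delta_1\delta_3$, and let $\eta_{i,\tau}$ be the variation of the $\tau$-weight of $\delta_i$.
\end{defi}

Over $K$ the maps in (D4) form a line, and they land in the summand $\chi^\perp$. By \cite[\S4.4]{KPX}, the cohomology of a family of $(\varphi,\Gamma)$-modules is computed by a perfect complex compatible with base change. A minimal complex for $D_{rig}(\rho|_{G_v})(\delta_1^{-1})$ therefore begins with a module of rank one, and (D4) says that its first differential vanishes. In particular (D1)--(D4) pass to quotients, to subrings containing the data, and to fiber products.

\begin{lemm}\label{lemgen}
Let $\mathfrak M$ be the maximal ideal of a graded deformation. The dual of $\mathfrak M/\mathfrak M^2$ vanishes in degree $2$, and this does not use (D2). In degrees $1,-1,-2$ it embeds, by the entries $\rho_{12},\rho_{32},\rho_{31}$, in
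\[H,\qquad H^1(G_{E,S},\chi^\perp),\qquad H^1(G_{F,S},K(-1)).\]
In degree $0$, the space $\mathfrak M/\mathfrak M^2$ is spanned by the $\eta_{i,\tau}$ and the $t_j$.
\end{lemm}
\begin{proof}
A linear form on a piece of non-zero degree gives a deformation over $K[\varepsilon]$ with $t_j=0$ and $\delta_1$ constant, which factors through $G_{E,S}$. Its non-diagonal entries are cocycles vanishing at $\gamma_0$, and such a cocycle is zero if it is a coboundary.

In degree $2$ we get a class in $H^1(E,K(1))$, trivial outside $p$. By (D4) it is crystalline at $p$. Its $\tau$-logarithm vanishes for $\tau\in\Sigma\setminus\{\tau_0\}$, since $\delta_1(x_1)$ and $\chi^\perp$ have the same $\tau$-weight. So it is a unit, and it is zero by \eqref{leo}.

In degree $1$, (D4) puts the class of $\rho_{23}$ in $H^1_f$, and (D2) identifies it with the conjugate of the class of $\rho_{12}$, up to sign. In degree $-1$, (D2) determines $\rho_{21}$ from $\rho_{32}$. In degree $-2$, (D2) gives $\kappa(cgc)=-\kappa(g)$ for the cocycle $\kappa=\rho_{31}/\chi$, so its class descends to $F$.

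In degree $0$, suppose that $\eta=t=0$. The representation is diagonal, and by (D4) its third character differs from $\delta_1$ by an algebraic character. So the three characters have constant weights, are trivial on the $\sigma_j$, and are finitely ramified outside $p$. They are constant by class field theory, and then so is $\delta_1$.
\end{proof}

Let $m$ be the dimension of the space of locally trivial classes in $H^1(G_{E,S},\chi^c\epsilon)$. By Poitou--Tate duality and the Euler characteristic formula, $H^1(G_{E,S},\chi^\perp)$ has dimension $d+m$. In the same way $H^1(G_{F,S},K(-1))$ has dimension $d$, because $H^1(G_{F,S},K(2))=0$ by Soul\'e \cite{Sou}.

Choose bases $(\xi_i)$ of $H$, $(\upsilon_i)$ of $H^1(G_{E,S},\chi^\perp)$, and a basis of the third space. Evaluate $\rho_{12},\rho_{32},\rho_{31}$ on fixed elements of $K[\Gamma_E]$ dual to these bases. We get elements
\[X_1,\dots,X_n\ \ (\text{degree }1),\qquad Y_1,\dots,Y_{d+m}\ \ (\text{degree }-1),\qquad C_1,\dots,C_d\ \ (\text{degree }-2).\]
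Let $\cS$ be the graded ring obtained from $K[\eta,t,X,Y,C]$ by completing its part of degree zero at the origin. Every graded deformation is a quotient of $\cS$, and the kernels are stable under finite intersections. The quotient $\cU$ of $\cS$ by their intersection is the universal graded deformation. Its reducibility ideal is $\fr=\cU_1\cU_{-1}\subset\cU_0$. The ring $\cU_0$ is topologically generated by the traces of $\rho$, the values of $\delta_1$ and the $t_j$.

\subsection{Local equations at $p$}\label{sslocal}
Fix $\tau\in\Sigma$, and omit it from the notation. For a graded deformation, let $D$ be the $\tau$-component of Fontaine's module $D_{pdR}$; see \cite[\S\S3.1--3.3]{BHS}. It is free of rank three. It has an operator $\nu$ and a $\nu$-stable Hodge filtration by direct summands, and on the graded pieces $\nu$ is the variation of the Sen operator.

By (D4) at the place of $\tau$, and by (D2) and (D4) at the conjugate place, we get an eigenvector $e_1\in D$ and an eigenvector $e_3^*\in D^*$. They are orthogonal, since $\chi^{sm}\neq\chi^{\perp,sm}$. Complete them to a homogeneous basis $e_1,e_2,e_3$ lifting the summands $\chi^\perp,1,\chi$. The filtration step $\Fil^{1-a}D$ is the kernel of a linear form $\ell$, and in this basis
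\[\nu=\begin{pmatrix}\eta_1&\nu_{12}&\nu_{13}\\&\eta_2&\nu_{23}\\&&\eta_3\end{pmatrix},\qquad \ell=(\beta,\alpha,1).\]
In the limit we get elements $\alpha,\beta,\nu_{12},\nu_{23},\nu_{13}$ of $\cU$, of degrees $1,2,-1,-1,-2$. If $\eta_*$ is the variation of the Sen weight lifting $-a$, then $\ell\nu=\eta_*\ell$, so
\begin{equation}\label{eqloc}
\beta\nu_{12}+\alpha(\eta_2-\eta_*)=0,\qquad \beta\nu_{13}+\alpha\nu_{23}=\eta_*-\eta_3 .
\end{equation}

\subsection{The height}\label{ssheight}
Let $\xi\in H\otimes\overline K$. We look for an upper triangular representation of $G_{E,S}$ satisfying (D2), with diagonal $(\chi_1,\chi_2,\chi_3)$ and $\rho_{12}=\xi$. View it as a homomorphism $G_{F,S}\to\GL_3\rtimes\{1,c\}$; the upper right corner is then the module $K(1)$. The obstruction lies in $H^2(G_{F,S},\overline K(1))$. It vanishes locally because $H^1_f$ is isotropic, so it vanishes. The solutions form a torsor under $\cO_{F,S}^\times\otimes\overline K$.

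All solutions are de Rham at $p$, since $\nu$ could only be supported in the corner, where it would not preserve the filtration. An $S$-unit changes the monodromy at $v\in S$ by its valuation, so there are solutions without monodromy. For these, $\beta_\tau$ is defined using the basis of $D$ which diagonalizes the Weil group, and a unit changes $\beta_\tau$ by its $\tau$-logarithm. By \eqref{leo} there is a unique solution $\rho_\xi$ without monodromy such that $\beta_\tau=0$ for $\tau\neq\tau_0$.

This solution satisfies (D3) and (D4). After diagonalizing $\gamma_0$ it defines a $\overline K$-point of $\cU$, where $X=\xi$ and the other variables vanish. We put
\[\hgt(\xi)=\beta_{\tau_0}(\rho_\xi).\]
As $\beta_{\tau_0}$ has degree $2$, this is a quadratic form on $H$, defined up to a scalar. It is the construction of the cyclotomic height by mixed extensions \cite{Nek}, but we only use the definition just given. Let $Q\subset\PP(H)$ be its scheme of zeros.

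\subsection{Relations}
Let $\theta\in\{\chi,\chi^\perp\}$. Let $\xi,\xi^*$ be cocycles of $G_{E,S}$ for $\theta$ and $\theta^{-1}\epsilon$, such that $\xi\cup\xi^*=dz$ is a coboundary. For $g\in\cG$ put
\[[\xi,\xi^*](g)=z(g)+\frac{\xi(g)\xi^*(g)}{1-\theta(g)},\qquad \lambda_g(\xi,\xi^*)=[\xi,\xi^*](g)+[\xi,\xi^*](cgc).\]
This does not depend on $z$, because Kummer cocycles vanish on $\cG$. The identity $d(-z-\xi\xi^*)=\xi^*\cup\xi$ gives $[\xi^*,\xi]=-[\xi,\xi^*]$. Writing $\xi^c(g)=\xi(cgc)$, it follows that $\lambda_g(\xi,\xi'^c)$ is alternating in $\xi,\xi'\in H$.

Let $\upsilon_1^*,\dots,\upsilon_m^*$ be a basis of the locally trivial classes for $\chi^c\epsilon$. In one case we need a further class. Suppose that $a_{\tau_0}=1$. Then the entry $\nu_{12}$ at $\tau_0$ of a local extension of $1$ by $\chi^\perp$ is the $\tau_0$-component of its dual exponential, which is a non-zero linear form. If this form vanishes on all global classes, we say that we are in the \emph{degenerate case}. By Poitou--Tate duality there is then a class $\upsilon_0^*$ which represents the form at the place of $\tau_0$ and is trivial at the other places. Define linear forms in $t$ by
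\[\bA_{ki}(t)=\sum_j\lambda_{g_j}(\xi_i,\xi_k^c)\,t_j,\qquad \bN_{ki}(t)=\sum_j\lambda_{g_j}(\upsilon_i,\upsilon_k^*)\,t_j ,\]
where the row $\bN_0$ exists only in the degenerate case. All the cup products involved are locally trivial, hence trivial. The matrix $\bA$ is alternating.

\begin{prop}\label{proprel}
Let $\fa\subset\cS_0$ be the part of degree zero of the ideal $(\eta,Y,C)+(t)^2$. In $\cU$ there are relations $\mathsf f_k\in\cS_1$ for $1\le k\le n$, and $\mathsf g_k\in\cS_{-1}$ for $1\le k\le m$, with
\[\mathsf f_k\equiv\sum_i\bA_{ki}(t)X_i\mod\fa\cdot(X),\qquad \mathsf g_k\equiv\sum_i\bN_{ki}(t)Y_i\mod\fa\cdot(Y)+(C).\]
In the degenerate case, $\nu_{12,\tau_0}$ is a unit times $\sum_i\bN_{0i}(t)Y_i$ modulo $\fa\cdot(Y)+(C)$.
\end{prop}
\begin{proof}
As in Lemma \ref{lemgen}, the diagonal of $\rho$ modulo $\fa$ is $(\chi,1+\psi,\chi^\perp)$ and $\delta_1$ is constant. Here $\psi$ is additive and unramified at $S$, with $\psi(\sigma_j)=\psi(c\sigma_j^{-1}c)=t_j$. Applying \eqref{rec} to the cup product of $\psi$ with $S$-units, we see that $\psi$ is trivial at the places of $S$.

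Consider $\mathbf c=\rho_{12}/(1+\psi)$ with values in $\cU_1/\fa\cU_1$. It is a cocycle for $\chi(1-\psi)$, and by (D2) and (D4) it lies in $H^1_f$ at $p$. Write $\mathbf c=\sum X_i\xi_i+\mathbf c'$ with $\mathbf c'\equiv0\bmod(t)$. Then $d\mathbf c'=\sum X_i\,\psi\cup\xi_i$. Let $\xi^*=\xi_k^c$ and $\xi_i\cup\xi^*=dz_i$. The cochain
\[\kappa=\mathbf c'\cup\xi^*+\sum_iX_i\,\psi\cup z_i\]
is a cocycle. Its invariant at a place $v$ above $S$ is the local pairing $\langle\mathbf c,\xi^*\rangle_v$, which is zero.

On the group generated by $\phi_j$ and $\sigma_j$ we have $\xi^*=db$, with $b=\xi^*(g_j)/(\chi(g_j)^{-1}-1)$. There $\kappa$ is cohomologous to $\sum X_i\,\psi\cup(z_i+\xi_i\cup b)$. The homomorphism $z_i+\xi_i\cup b$ kills $\sigma_j$ and takes the value $[\xi_i,\xi^*](g_j)$ at $\phi_j$. So $\inv_j\kappa=t_j\sum_i X_i[\xi_i,\xi^*](g_j)$. The same holds for $\inv_j^c$ with $cg_jc$, and \eqref{rec} gives $\mathsf f_k$.

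Now make the same computation with $\rho_{32}/(1+\psi)$, with values in $\cU_{-1}/(\fa\cU_{-1}+\cU_1\cU_{-2})$, and with $\xi^*=\upsilon_k^*$. The sum of the invariants above $S$ is zero for $k\geq1$, and is a unit times $\nu_{12,\tau_0}$ for $k=0$.
\end{proof}

\subsection{Choosing the auxiliary places}\label{sschoice}

\begin{prop}\label{propchoice}
One can choose $g_1,\dots,g_r\in\cG$ with the following properties.
\begin{enumerate}
\item The linear forms $\bA_{ki}$ for $k<i$, together with all the $\bN_{ki}$, are linearly independent.
\item Let $\xi\in H\otimes\overline K$ be non-zero. There are tangent vectors to $\Spec\cU$ at $\rho_\xi$ along which $\eta$, $Y$, $C$ and $\bN(t)$ vanish, and along which those of $\alpha_{\tau_0},\beta_{\tau_0}$ that vanish at $\rho_\xi$ have any prescribed derivatives.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal N=\ker(\chi,\epsilon)\subset G_{E,S}$. For a non-trivial character $\theta$ of $G_{E,S}/\mathcal N$, restriction embeds $H^1(G_{E,S},\theta)$ in the $\theta$-eigenspace of $\Hom(\mathcal N,K)$. The characters $\chi,\chi^\perp,\chi^c\epsilon$ and their conjugates by $c$ are six distinct characters.

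(1) Let $n_1,n_2\in\mathcal N$. Replacing $g$ by $[n_1,n_2]g$ preserves $\cG$, and it changes $\lambda_g(\xi,\xi^*)$ by
\[-(\xi\wedge\xi^*+\xi^c\wedge\xi^{*c})(n_1,n_2).\]
For the pairs which define the forms in (1), these alternating forms on $\mathcal N$ are linearly independent. So the corresponding functions on $\cG$ are independent, and (1) holds for every large enough finite subset.

(2) The span $\mathfrak w$ of the matrices $E_{12},E_{13},E_{22},E_{23}$ is a $G_{F,S}$-submodule of $\mathrm{ad}\,\rho_\xi$. Move the coordinates $\alpha,\beta$ of the Hodge filtration at $\tau_0$ in the prescribed way, and move the filtration at $\bar\tau_0$ dually. This gives a potentially crystalline first order deformation of $\rho_\xi$ at one place, that is, a local class $\kappa_0$ with values in $\mathfrak w$ and with zero $E_{22}$-component. Take $\kappa_0=0$ at the other places of $S$. It is enough to find $t\in\overline K^r$ with $\bN(t)=0$, and a cocycle $\kappa:\Gamma\to\mathfrak w$ with local classes $\kappa_0$ and with $\kappa(\sigma_j)=t_j\pr(g_j)$. Indeed $(1+\varepsilon\kappa)\rho_\xi$ is then the desired tangent vector.

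Let $W=\mathfrak w^*(1)$. For $z\in H^1(G_{F,S},W)$ and $g\in\cG$ put $\mu_g(z)=\langle\pr(g),z(g)\rangle$. We claim that $\kappa$ exists as soon as
\begin{equation}\label{eqPT}
\langle\kappa_0,z\rangle=\pm\sum_jt_j\,\mu_{g_j}(z)\qquad\text{for all }z .
\end{equation}
Fix a lattice. The torsion of $H^2$ of $G_{F,S}$ with values in its Tate dual is finite. So, after multiplication by a fixed power of $p$, the local data are orthogonal modulo $p^i$ to all dual classes of $G_{F,S}$ modulo $p^i$. For $k$ large with respect to $i$, Poitou--Tate duality then gives a cocycle of $\Gamma_k$ modulo $p^i$ with these local classes and these restrictions to inertia. The limit along the ultrafilter gives $\kappa$.

It remains to solve \eqref{eqPT} together with $\bN(t)=0$. For this we must show that a relation
\begin{equation}\label{eqcomb}
\mu_g(z)+\sum_{k,i} c_{ki}\lambda_g(\upsilon_i,\upsilon_k^*)=0\qquad\text{for }g=g_1,\dots,g_r
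\end{equation}
forces $\langle\kappa_0,z\rangle=0$. The representations defined by the pairs $(\xi,z)$ are successive extensions of fixed characters of $G_{E,S}$, of bounded length, so they factor through a single linear algebraic group. Thus the triples $(\xi,z,(c_{ki}))$ form an affine variety, on which the left side of \eqref{eqcomb} is a regular function for each $g$. By Noetherianity we may choose the $g_j$ so that \eqref{eqcomb} implies the same relation for all $g\in\cG$.

Let $w_{ij}\in W$ be dual to $E_{ji}$, and let $z_{ij}$ be the coordinates of $z$. The module $W$ has the trivial quotient $w_{31}$, the middle layer $\chi\,w_{32}\oplus\chi^c\,w_{21}$, and the submodule $\overline Kw_{22}$. Let $\xi'$ be the entry $(2,3)$ of $\rho_\xi$ on $\mathcal N$; it is a non-zero eigenvector for $\chi^c$. By \eqref{leo}, $z_{31}$ is a multiple of $\log\epsilon$. So it vanishes on $\mathcal N$, and $z_{32},z_{21}$ are homomorphisms on $\mathcal N$. Replacing $g$ by $[n_1,n_2]g$ changes $\mu_g(z)$ by
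\[(\xi'\wedge z_{32}-\xi\wedge z_{21})(n_1,n_2).\]
For $\gamma\in G_{E,S}$ and $n_1\in\mathcal N$ the cocycle relation gives
\[z_{32}(\gamma n_1\gamma^{-1})=\chi(\gamma)\bigl(z_{32}(n_1)+z_{31}(\gamma)\xi(n_1)\bigr).\]
Hence $z_{32}$ is a generalized eigenvector for $\chi$, and in the same way $z_{21}$ is one for $\chi^c$. Separating generalized eigenspaces in \eqref{eqcomb}, we find $\xi'\wedge z_{32}=\xi\wedge z_{21}$, so $z_{32}$ is a multiple of $\xi$ on $\mathcal N$. The last display then gives $z_{31}=0$. After subtracting a multiple of the coboundary of $w_{31}$, the class of $z$ in the middle layer vanishes. So $z$ comes from $\overline Kw_{22}$, and it is orthogonal to $\kappa_0$.
\end{proof}

We fix such a choice from now on.

\section{Constructing the patched eigenvariety}

\subsection{Patching}
A \emph{refined family} at $x$ will mean a reduced affinoid, finite over a polydisc in the variables $(\eta,t)$ and torsion free over it, with a marked point above the origin and the following data. It carries a continuous pseudocharacter $T=T^\perp$ of $\Gamma_E$ and characters $\delta_i$ as in \S\ref{ssweights}, which specialize to $x$. Condition (D3) holds modulo $\ker T$. Finally, at the points whose weights are integral, close to those of $x$ and have large gaps, the semisimple representation with trace $T$ is de Rham at $p$, with weights $h_{i,\tau}$ and Weil--Deligne constituents $\delta_i^{sm}$. Put $\Lambda=K[[\eta,t]]$.

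\begin{prop}\label{proppatch}
For each of our points $x$ there is a finite free $\Lambda$-module $\cM^\infty_x$, with a faithful action of a finite $\Lambda$-algebra $A_x$, such that:
\begin{enumerate}
\item $\cM_x^\infty/(t)\simeq\cM_x$ as Hecke modules;
\item Proposition \ref{propwall} holds over $\Lambda$, with modules $\cM_x^{\infty,par}$;
\item $\cM^\infty_x$ has a $\Lambda$-bilinear form with the first two properties of Proposition \ref{proppair}, which reduces modulo $(t)$ to that of $\cM_x$, up to a unit of the Hecke algebra;
\item if $\cM_x\ne0$, then $A_x$ is the completed local ring of a refined family, and is generated by $T$, $\delta$ and $t$; de Rham points accumulate at $x$ in the support of $\cM_x^{\infty,par}$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{The Banach module.} Let $\Lambda^\circ=\cO_K[[\eta/p^l,t/p^l]]$ with $l$ large, and let $\mathfrak n$ be its maximal ideal. At $q_{j,k}$ take the parahoric level of matrices whose last row is $(0,0,*)$ modulo a uniformizer $\varpi$. Take the nebentypus on the last entry which corresponds to $\sigma_j\mapsto1+t_j$, and let $V_j$ be the Hecke operator of $\mathrm{diag}(1,1,\varpi)$, where $\varpi$ corresponds to $\phi_j$.

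Let $\mathcal F_k$ be the module of forms of this level with values in the unit ball of $\cC_\lambda$ modulo $\mathfrak n^k$, localized at the residual eigensystem. It is free over $\Lambda^\circ/\mathfrak n^k$. The module $\varprojlim_i\prod_{\rm ultra}\mathcal F_k/\mathfrak n^i$ is topologically free. Over a small closed polydisc $\Omega$ it gives an orthonormalizable Banach module $\mathcal F$.

Let $R$ be the deformation ring of the residual determinant of $\Phi_E$; it is Noetherian \cite{Ch14}. It acts on each $\mathcal F_k$, since the elements of $\mathcal F_k$ are locally constant functions. So $R$, the $V_j$ and the operators at $p$ act on $\mathcal F$ by commuting operators of norm at most $1$. Let $P_j\in R[Z]$ be the characteristic polynomial of $\phi_j$.

\emph{A summand of finite rank.} Set $t=0$. Modulo $p^k$ the Iwahori--Hecke algebra at $q_{j,k}$ is the group algebra of $\ZZ^3\rtimes\mathfrak S_3$. Let $Z_1,Z_2,Z_3$ be the basis of $\ZZ^3$. Our level corresponds to the $\mathfrak S_2$-invariants and the spherical level to the $\mathfrak S_3$-invariants. We have $V_j=Z_3$ and $P_j=\prod(Z-Z_i)$. Let $\tr_j$ be the trace to spherical level. If $(P_j(Z)-P_j(Z'))/(Z-Z')=\sum a_i(Z)b_i(Z')$, then
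\[P_j'(V_j)=\sum_ia_i(V_j)\,\tr_j\,b_i(V_j).\]
So $U'=U\prod_jP_j'(V_j)$ factors through finitely many copies of the ultrapower of the space of level $K^p\Iw$. There $U$ is compact, with the same part of finite slope as on the original space. Hence $U'$ is compact on the fiber of $\mathcal F$ at the origin.

At $x$, the number $1$ is a simple root of $P_j$. We extend $x$ by $V_j\mapsto1$, so that $U'(x)\neq0$. The Riesz projector of this eigenvalue is a limit of polynomials in $U'$. After shrinking $\Omega$, one of these polynomials is almost idempotent on all of $\mathcal F$. Newton's iteration turns it into an idempotent, whose image is finite free over $\cO(\Omega)$. We localize this image at $x$, apply $\be$, complete and dualize, and get $\cM_x^\infty$. Let $A_x$ be generated over $\Lambda$ by $R$, the $V_j$ and the operators at $p$.

The displayed formula shows that $\prod\tr_j$ is an isomorphism on the localization at $t=0$, which proves (1). The complex in (2) is defined at each level, and it is exact because it is so modulo $(t)$. Every component of a support contains a component of the support modulo $(t)$. At the generic point of the latter the module is cyclic and, being flat with reduced fiber, it is a regular local ring. This proves (2), and shows that $A_x$ is reduced.

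\emph{The pairing.} The construction of Proposition \ref{proppair} applies at each level. At $q_{j,k}$ we take for $\dagger$ the transposition followed by conjugation by $\mathrm{diag}(1,1,\varpi)$; it fixes the level, the nebentypus and $V_j$. The patched forms with values in $\cC_\lambda^*$ pair with $\mathcal F$ without kernel on either side, so our idempotent cuts out $\cM^\infty_x$ in them. At $t=0$, if $w'$ is spherical at $q_{j,k}$, the pairing of $w$ with $V_j^{\pm1}w'$ is the spherical pairing of $\tr_jw$ with $w'$. This gives (3).

\emph{Galois properties.} The maximal ideal $\fm_R$ is topologically nilpotent on the summand, so we get a continuous pseudocharacter $T$ of $\Phi_E$. An element $\gamma$ of $\ker(\Phi\to\Gamma)$ is a limit of elements of the kernels of $\Phi\to\Gamma_k$. So, for every $i$, the operator $T(g\gamma)-T(g)$ is a combination of generators of $\fm_R^i$ with coefficients of norm at most $1$. It is therefore zero, and $T$ factors through $\Gamma_E$.

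At $v\in S$ prime to $p$, the operator $f\cdot(T(g\sigma)-T(g))$ kills all classical forms if $\sigma$ is in the inertia group and $\chi(\sigma)=1$. This gives the first part of (D3).

Let $q$ be the norm of $q_{j,k}$. Put $\tilde P(Z)=(P_j(Z)-P_j(V_j))/(Z-V_j)$ and $\mathsf d=\tilde P(V_j)\tilde P(qV_j)\tilde P(q^{-1}V_j)$. A local component with vectors of our level is a subquotient of a principal series in which two characters are unramified. The eigenvalues of $V_j$, suitably normalized, are the Frobenius values of the remaining character. On a generalized eigenspace, either $\mathsf d^3=0$, or this character is neither equal nor linked to the other two. In the second case the representation is irreducibly induced from this character and a spherical representation of $\GL_2$. So for all $g$ the operator
\[\mathsf d^3\cdot T\Bigl(g\bigl[(\sigma_j-1)\tilde P(V_j)-t_j\tilde P(\phi_j)\bigr]\Bigr)\]
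kills all classical forms, where $1+t_j$ is read as the diamond operator. In the limit $\mathsf d=P_j'(V_j)^3$ is a unit, and (D3) follows. Also $V_j$ is a simple root of $P_j$, so it is not needed as a generator.

Finally take a point of integral weight with large gaps, $t$ being arbitrary. The estimate on $u$ in the proof of Proposition \ref{propwall} does not depend on the level. So the point occurs in the patched module with algebraic coefficients. By Appendix \ref{appA}, the pairs $(T,\delta^{sm})$ with the required de Rham property in this weight form a Zariski closed subset of a torus over $\Spec R[1/p]$. A fixed power of its ideal kills the classical forms of every level, since Jacquet modules have bounded length. So it kills the patched module, and our point lies in this subset. The same argument applies to $\ker\partial$.
\end{proof}

\subsection{The graded ring of a family}

\begin{prop}\label{propfam}
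Let $x$ be $x_0$, $x_1$ or some $y_\tau$. Let $A$ be the completed local ring of a refined family at $x$, generated by $T$, $\delta$ and $t$. There is a graded quotient $\cA$ of $\cU$, torsion free over $\cA_0=A$, whose representation has trace $T$. The following hold in $\cA$.
\begin{enumerate}
\item If $x=x_0$, or if $x=x_1$ and $\tau\neq\tau_0$, then $\beta=0$ and $\eta_2-\eta_3=\alpha\nu_{23}$ at $\tau$.
\item If $x=x_1$, put $s=\eta_2-\eta_1$ at $\tau_0$. Then $s\alpha+\beta\nu_{12}=0$ and $\eta_1-\eta_3=\beta\nu_{13}+\alpha\nu_{23}$ at $\tau_0$. If $a_{\tau_0}\geq2$, then $s\in\beta\cA_{-2}$.
\item If $x=y_\tau$, then $\alpha=0$ at $\tau$.
\item For $x=x_0$ or $x_1$, the pseudocharacter is irreducible at each generic point of $\Spec A$.
\item Let $A=A_x$, and consider the simple wall $\eta_{i+1,\tau}=\eta_{i,\tau}$. Then $\nu_{i,i+1}$ vanishes at each generic point of the support of $\cM_x^{\infty,par}$ where $T$ is irreducible.
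\end{enumerate}
Moreover $\cM_x=0$ for every point $x$ as in \S\ref{ssweights} with $h_{1,\tau}(x)>1-a_\tau$ for some $\tau\in\Sigma$.
\end{prop}
\begin{proof}
Let $\mathcal K$ be the total fraction ring of $A$. By \cite[Theorem 1.4.4]{BC09}, applied with the spectral idempotents of $\gamma_0$, the algebra $A[\Gamma_E]/\ker T$ is a generalized matrix algebra $(A_{ij})\subset M_3(\mathcal K)$. The anti-involution $g\mapsto cg^{-1}c$ sends $\gamma_0$ to $-\gamma_0$, so it exchanges the indices $1$ and $3$. At a generic point, the algebra is therefore $M_3$, or has the blocks $\{1,3\}$ and $\{2\}$, or is diagonal. In the first case the anti-involution is given by an antidiagonal form. This form is symmetric as the dimension is odd, and we scale the basis so that it is $J$. Then $A_{12}=A_{23}$ and $A_{21}=A_{32}$. Let $\cA\subset\mathcal K[z^{\pm1}]$ be generated by the $A_{ij}z^{j-i}$. It is reduced, and $\cA_0=A$.

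This construction spreads out over an affinoid neighborhood of $x$ \cite[Lemma 4.3.7]{BC09}. It gives a reduced rigid space $\mathcal Y$ carrying a true representation. Over a dense Zariski open set, $\mathcal Y$ is smooth over the family and its representations are semisimple. So the de Rham points with large gaps are Zariski dense in $\mathcal Y$. At such a point the slopes of the $\delta^{sm}_i$ are far apart, so there is no monodromy, and the line of $\delta_1^{sm}$ gives a non-zero map $\cR(\delta_1)\to D_{rig}(\rho)$.

By \cite{KPX} such a map then exists at every point. At the origin it lands in $\chi^\perp$, which forces $h_{1,\tau}(x)\leq1-a_\tau$ and proves the last assertion. At the origin these maps form a line, and the first differential of the minimal complex vanishes on a dense set, hence vanishes. So the map lifts to the Artinian quotients of $\cA$. Multiplying $\delta_1$ by the algebraic character $\delta_1(x_1)/\delta_1(x)$ gives (D4). By density, the Sen weights are the $h_{i,\tau}$, and $\det\rho=\delta_1\delta_2\delta_3$.

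Lemma \ref{lemgen} in degree $2$ now gives $A_{13}=A_{12}^2$. This excludes the blocks $\{1,3\},\{2\}$. So (D2) holds, and $\cA$ is a quotient of $\cU$.

In case (1), $\delta_1$ has $\tau$-weight $1-a_\tau$ at $x$, so $e_1\in\Fil^{1-a}$ and $\beta=0$. Also $\eta_*=\eta_2$, and we apply \eqref{eqloc}. In case (2) we have $\eta_*=\eta_1$. If $a\geq2$, the line $\Fil^0\subset\ker\ell$ is spanned by a vector $\gamma e_1+e_2-(\alpha+\beta\gamma)e_3$, on which $\nu$ acts by $\eta_3$. So $\eta_2-\eta_3=(\alpha+\beta\gamma)\nu_{23}$, and $s=\beta(\gamma\nu_{23}-\nu_{13})$. In case (3), $\delta_3$ has $\tau$-weight $-a_\tau$ at $x$, so $e_3^*$ kills $\Fil^{1-a}$ and $\ell=e_3^*$.

By (1) and (2) the reducibility ideal contains a non-zero element of $\Lambda$. This excludes the diagonal case and proves (4).

For (5), take $k$ large. The operator $\nu$ is the completion of an analytic endomorphism, namely the part with eigenvalues near $0$ of the connection on the $\tau$-component of $\Fil^{-k}D_{dif}/\Fil^kD_{dif}$. This connection is semisimple at de Rham points. So $\nu-\eta_i$ has rank at most one on the part of $\mathcal Y$ over the components in question. One of its minors is $\nu_{i,i+1}$ times the difference between $\eta_i$ and the remaining eigenvalue. This difference is not zero at their generic points.
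\end{proof}

For $x=x_0$ or $x_1$ we can eliminate some variables. Modulo $\fr$, the diagonal characters lifting $\chi_3,\chi_2,\chi_1$ have weight variations $\eta_1,\eta_2,\eta_3$. The ratio of the first and the last is invariant under $c$ and trivial on the $\sigma_j$. By \eqref{leo}, $\eta_{3,\tau}-\eta_{1,\tau}$ is therefore independent of $\tau$ modulo $\fr$. Combined with (1) and (2), this expresses every $\eta_{i,\tau}$ modulo $\fr$ as a linear form in the $\eta_{1,\tau}$ and $s=\eta_{2,\tau_0}-\eta_{1,\tau_0}$. From now on $\eta$ stands for these $d+1$ variables, and $\cS$ is the corresponding ring. It still surjects onto $\cA$, and nothing changes modulo $(\eta,Y,C)$.

\section{Application to Selmer groups}

\subsection{A family passing through $x_1$}

\begin{lemm}\label{lemexist}
Suppose that $L(\chi,0)=0$. Then $\cM_{x_1}\neq0$. If the sign of $\chi$ is $+1$, then $\cM_{x_0}\neq0$.
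\end{lemm}
\begin{proof}
Take the cuspidal representation of $G^*$ from \S\ref{ssrog}, and the Shimura datum for which it is holomorphic. The Jacquet module of the Langlands quotient $\pi^n_v$ contains the ordering $(\chi^\perp,1,\chi)$. The lowest $K$-type of $\pi^n_\tau$ gives the weight $(1-a_\tau,-a_\tau,0)$; see \cite[\S\S10.2--10.5]{Her1} for these two local computations. The lowest $K$-type of $\pi^s_{\tau_0}$ gives the dominant weight. So we get a holomorphic cuspidal eigenform of finite slope, fixed by $\be$, whose eigenvalues are $x_0$ if the sign is $+1$ and $x_1$ if it is $-1$.

The overconvergent, locally analytic holomorphic cusp forms of bounded slope form finite projective modules over open subsets of the weight space, and they are classical in weights with large gaps. Under the hypotheses of Theorem \ref{thHer} this is the construction of \cite{Her1}, and in general it is contained in \cite[\S6]{BP}. So our eigenform lies in a refined family, with $r=0$, whose classical points are cuspidal and are not killed by $\be$.

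By Proposition \ref{propfam}(4), the classical points with irreducible Galois representation accumulate at our point. They are stable, so they occur for $G$. Their slopes are bounded, and the support of the module of forms for $G$ is finite over the weight space in bounded slope. So the limit point lies in this support; this is the argument of \cite{Ch05}. Finally $\cM_{x_0}\neq0$ implies $\cM_{x_1}\neq0$ by Proposition \ref{propwall}.
\end{proof}

\subsection{The blow-ups}
Let $P=\Proj\bigoplus_{k\geq0}\cS_k$. It is a regular scheme whose closed fiber is $\PP(H)$. An element of $\cS_k$, for any $k\in\ZZ$, is a section of $\cO(k)$ on it.

Let $i\in\{0,1\}$ and suppose that $\cM_{x_i}\ne0$. Let $\cA$ be the graded ring of $A_{x_i}$ and put $Z_i=\Proj\bigoplus_{k\geq0}\cA_k\subset P$. By Proposition \ref{propfam}(4), this is the blow-up of $\Spec A_{x_i}$ along the faithful fractional ideal $A_{12}$. So it is not empty, and it has dimension $3d+r$ at each closed point. The complement $Z_i^{irr}$ of $\{Y=C=0\}$ maps isomorphically onto the locus where $T$ is irreducible.

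We write $\alpha,\beta,\nu_{12}$ for lifts to $\cS$ of these elements of $\cU$ at $\tau_0$. By Proposition \ref{propfam}, $Z_i$ satisfies one equation besides the $\mathsf f_k$ and $\mathsf g_k$:
\[\mathsf h=\begin{cases}\beta&\text{if }i=0,\\ s-\beta\gamma'\ \text{ for some }\gamma'\in\cS_{-2}&\text{if }i=1,\ a_{\tau_0}\geq2,\\ s\alpha+\beta\nu_{12}&\text{if }i=1,\ a_{\tau_0}=1.\end{cases}\]

\begin{prop}\label{propZ}
Let $\xi$ be a closed point of $Z_i$ with $X_l(\xi)\neq0$. The ideal of $Z_i$ at $\xi$ is generated by the $\mathsf f_k$ for $k\neq l$, the $\mathsf g_k$ and $\mathsf h$. The scheme $Z_i$ is a normal local complete intersection, and the complement of $Z_i^{irr}$ has codimension at least $2$. The scheme $Z_0$ is regular in codimension $2$. The closed fiber of $Z_1$ is $\PP(H)$, and that of $Z_0$ is a union of connected components of $Q$.
\end{prop}
\begin{proof}
Let $O$ be the quotient of $\widehat\cO_{P,\xi}$ by the $\mathsf f_k$ with $k\neq l$. By Proposition \ref{propchoice}(1) the forms $(\bA(t)\xi)_k$ for $k\neq l$ are independent. So $O$ is regular of dimension $3d+r+m+1$. Write $\mathsf g_k\equiv\sum_jN_{kj}Y_j$ modulo $(C)$, with $N_{kj}\equiv\bN_{kj}(t)$ modulo $\fa$. By Proposition \ref{propchoice}, the following are part of a regular system of parameters of $O$: the $\eta$, $Y$, $C$, the $N_{kj}$, the $\bN_{0j}$ in the degenerate case, and those of $\alpha,\beta$ which vanish at $\xi$.

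The ring $K[N,Y]/(NY)$, for a generic matrix $N$ of size $m\times(d+m)$, is a complete intersection. Its singular locus is $\{Y=0,\ \rank N<m\}$, which has codimension $2d+1\geq3$. So it is a normal domain, regular in codimension $2$.

Let $O'=O/(\mathsf g,\mathsf h,C)$. Unless $i=1$, $a_{\tau_0}=1$ and $\alpha(\xi)=0$, the equation $\mathsf h$ eliminates the parameter $\beta$ or $s$. Then $O'$ is a power series ring over the completion of $K[N,Y]/(NY)$, with scalars extended to the residue field.

In the remaining case $\mathsf h=s\alpha+\beta\nu_{12}$, with $\nu_{12}\in(Y)$ modulo $(C)$. By the formal Morse lemma, $O'=O''[[s,\alpha]]/(s\alpha+\varphi)$. Here $O''$ is a power series ring of the kind just described, and $\varphi\equiv\beta\nu_{12}$ modulo $(s,\alpha)+(Y)^2$. Now $\beta$ is a unit or a parameter. The coefficients of $\nu_{12}$ on the $Y_j$ include a unit or, in the degenerate case, are further parameters. So $\varphi\neq0$, and $O'$ is normal.

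In all cases $\dim O'=2d+r$, so $(\mathsf g,\mathsf h,C)$ is a regular sequence. Hence $O/(\mathsf g,\mathsf h)$ is a complete intersection of dimension $3d+r$, whose singular locus has codimension at least that of $O'$. It is a normal domain, and it surjects onto $\widehat\cO_{Z_i,\xi}$, which has the same dimension. So the two rings are equal. The locus $Y=C=0$ has codimension $2d$.

On $\PP(H)$ all the equations vanish, except for $\mathsf h=\beta$, which becomes $\hgt$. So the closed fiber is open and closed in $\PP(H)$ if $i=1$, and in $Q$ if $i=0$.
\end{proof}

\begin{prop}\label{propQ}
If $Q$ is empty then $\cM_{x_0}=0$. If $L(\chi,0)=0$ and $Q$ is not empty, then $\cM_{x_0}\neq0$ and the closed fiber of $Z_0$ is $Q$.
\end{prop}
\begin{proof}
The first assertion follows from Proposition \ref{propZ}. For the second, let $\xi\in Q$. By Lemma \ref{lemexist} and Proposition \ref{propZ}, $\xi$ lies on $Z_1$. Since $\mathsf h\in(s,\beta)$, the locus $s=\beta=0$ in $Z_1$ contains a prime divisor $\mathcal D$ through $\xi$. Its generic point is in $Z_1^{irr}$, so it is a prime $\mathfrak p$ of height one of $A_{x_1}$, lying over $(s)\subset\Lambda$. In particular $\eta_1-\eta_3$ at $\tau_0$ is not in $\mathfrak p$, so $\alpha$ does not vanish on $\mathcal D$ by Proposition \ref{propfam}(2). The equation $s\alpha=-\beta\nu_{12}$ gives
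\[\ord_{\mathcal D}(s)=\ord_{\mathcal D}(\beta)+\ord_{\mathcal D}(\nu_{12})>\ord_{\mathcal D}(\nu_{12}).\]

The left side is the length of $\cM^\infty_{x_1}/s$ at $\mathfrak p$. The right side bounds the length of $\cM^{\infty,par}_{x_1}$, by Propositions \ref{proppatch}(2) and \ref{propfam}(5). By the exact sequence of the wall, $\mathfrak p$ is in the support of $\cM_{x_0}^\infty/s$.

We obtain a local homomorphism $A_{x_0}\to A_{x_1}/\mathfrak p$ compatible with the pseudocharacters. At an irreducible point the pseudocharacter determines $[X_1:\dots:X_n]$. So the generic point of $\mathcal D$ maps to the closed subscheme $Z_0$ of $\PP(H)\times\Spec A_{x_0}$, and its specialization $\xi$ does too.
\end{proof}

\subsection{Conclusion}
Suppose that $L(\chi,0)=0$ and that $Q$ is not empty. Appendix \ref{appB} deduces the following from Propositions \ref{propZ} and \ref{propQ}.

\begin{lemm}\label{lemcoh}
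The group $\Pic(Z_0)$ is torsion free and the dualizing sheaf of $Z_0$ is $\cO(3d)$. For $k\geq1$, restriction gives an isomorphism $H^0(Z_0,\cO(k))\otimes_{A_{x_0}}K\simeq H^0(Q,\cO(k))$.
\end{lemm}

\begin{theo}\label{thM}
There is an isomorphism of $A_{x_0}$-modules $\cM^\infty_{x_0}\simeq H^0(Z_0,\cO(d))$.
\end{theo}
\begin{proof}
Write $\cM=\cM^\infty_{x_0}$ and $s_\tau=\eta_{3,\tau}-\eta_{2,\tau}$. The walls through $x_0$ are the $s_\tau=0$, which lead to $y_\tau$, and the walls $\eta_{3,\tau}=\eta_{1,\tau}$ for $a_\tau\geq2$. The latter lead to points with $h_{1,\tau}=0>1-a_\tau$, whose modules vanish by Proposition \ref{propfam}.

By Proposition \ref{proppatch}(2) and (3), the discriminant of the pairing on $\cM$ is divisible by $\prod_\tau s_\tau^{\rank\cM_{y_\tau}}$. By Proposition \ref{proppair} the quotient is a unit modulo $(t)$, hence a unit. The cokernel of $\cM\to\Hom_\Lambda(\cM,\Lambda)$ surjects onto the dual of $\cM^\infty_{y_\tau}/s_\tau$, and both have the same length at $(s_\tau)$. So the cycle of this cokernel in codimension one is
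\[\sum_{\tau\in\Sigma}\,[\cM^\infty_{y_\tau}/s_\tau].\]

On $Z_0$ we have $s_\tau=-\alpha_\tau\nu_{23,\tau}$. So along a prime divisor, $\cM/s_\tau$ is cyclic of length $\ord(\alpha_\tau)+\ord(\nu_{23,\tau})$. Its quotient $\cM^{\infty,par}_{x_0}$ has length at most $\ord(\nu_{23,\tau})$, as in the previous proof. Its submodule $\cM^\infty_{y_\tau}/s_\tau$ is killed by the ideal $\alpha_\tau\cU_{-1}$ of $\cU_0$, by Proposition \ref{propfam}(3). Since $\cU_{-1}$ generates $\cO(-1)$ on $Z_0^{irr}$, this submodule has length at most $\ord(\alpha_\tau)$. Both bounds are therefore equalities, and $[\cM^\infty_{y_\tau}/s_\tau]$ is the divisor of the section $\alpha_\tau$ of $\cO(1)$.

Let $Z^\circ$ be the regular locus of $Z_0^{irr}$. Its complement has codimension at least two, both in $Z_0$ and in $\Spec A_{x_0}$. The module $\cM$ is maximal Cohen--Macaulay of generic rank one, so it defines a line bundle $\cL$ on $Z^\circ$. The pairing is a map from $\cL^{\otimes2}$ to the dualizing sheaf, and we have just shown that its divisor is that of $\prod_\tau\alpha_\tau$. By Lemma \ref{lemcoh},
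\[\cL^{\otimes2}\simeq\cO(3d-d)=\cO(2d).\]

So $\cL(-d)$ extends to a line bundle with trivial square on the regular locus of $Z_0$, which defines an \'etale double cover. The scheme $Z_0$ is a local complete intersection and is regular in codimension $2$. By Grothendieck's purity theorem \cite[X, 3.4]{SGA2} the cover extends to an \'etale cover of $Z_0$. Hence $\cL(-d)$ extends to a $2$-torsion line bundle on $Z_0$, which is trivial by Lemma \ref{lemcoh}. As $\cM$ is Cohen--Macaulay and $Z_0$ is normal,
\[\cM=H^0(Z^\circ,\cL)\simeq H^0(Z^\circ,\cO(d))=H^0(Z_0,\cO(d)).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
If $Q$ is empty, both spaces vanish by Proposition \ref{propQ}. Otherwise \eqref{eqdual}, Proposition \ref{proppatch}(1), Theorem \ref{thM} and Lemma \ref{lemcoh} give
\[(\be S^\dagger(\chi))^*=\cM^\infty_{x_0}\otimes_{A_{x_0}}K\simeq H^0(Q,\cO(d)).\qedhere\]
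\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
If $L(\chi,0)\neq0$, then $H=0$ by \cite[Theorem 14.2]{Kat}, and $m^\dagger(\chi)=0$ by Proposition \ref{propQ}.

Suppose that $L(\chi,0)=0$. Then $n\geq1$, since $Z_1$ is not empty. So $Q$ is empty exactly when $n=1$ and $\hgt\neq0$. By Lemma \ref{lemexist} and Proposition \ref{propQ}, this cannot happen if the sign is $+1$. When $Q$ is not empty we have $H^0(Q,\cO(1))=H^*$, and Theorem \ref{thB} gives $\be S^\dagger(\chi)\simeq H^1_f(E,\chi_p)$.
\end{proof}

\appendix
\section{Potentially semistable points}\label{appA}

The following is a variant for pseudocharacters of a theorem of Kisin \cite{Kis}.

\begin{lemm}
Let $R$ be a complete local Noetherian $\cO_K$-algebra with finite residue field, carrying a continuous determinant of a profinite group $\Pi$. Let $L/\QQ_p$ be finite and $G_L\to\Pi$ a continuous homomorphism. Fix Hodge--Tate weights and a finite Galois extension $L'/L$. Consider the closed points $z$ of $\Spec R[1/p]$ whose semisimple representation $\rho_z$ is semistable over $L'$ with these weights. They form a Zariski closed set. For each $w$ in the Weil group of $L$, the graph of $z\mapsto\tr(w\mid WD(\rho_z))$ is Zariski closed.
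\end{lemm}
\begin{proof}
Pass to a component of the Zariski closure, and then to its normalization in a finite extension. We may so assume that $R$ is a normal domain, that the points in question are dense, and that the determinant comes from an absolutely semisimple representation over the fraction field. The trace form is non-degenerate on the image algebra, so there is a stable finite $R$-lattice $\mathcal V$ with continuous action.

On a dense open set $\mathcal V$ is free with semisimple fibers. So it embeds in the product of its semistable fibers. By compactness, every finite quotient of $\mathcal V$ is a quotient of a lattice in a finite sum of such fibers. By Liu's theorem \cite{Liu}, a representation whose finite quotients are of this form is semistable, with weights in the same range. So all the fibers of $\mathcal V[1/p]$ are semistable over $L'$.

Make $\mathcal V$ modulo torsion locally free by a blow-up of the rigid generic fiber of $R$. By \cite[Th\'eor\`eme C]{BeCo}, the modules $D_{st}$ of the fibers form a vector bundle. So the trace of $w$ and the coefficients of the Sen polynomial are analytic functions. They descend to the generic fiber, which is normal, and they are bounded because the weights are. By \cite[Theorem 7.4.1]{dJ} they lie in $R[1/p]$. The Sen polynomial is then constant, and the lemma follows.
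\end{proof}

\section{Calculations on projective space}\label{appB}

We prove Lemma \ref{lemcoh}. Filter $\cS$ by giving $X,t,\eta,Y,C$ the orders $0,1,2,2,4$. The initial forms of $\mathsf f_k$ and $\mathsf g_k$ are $(\bA X)_k$ and $(\bN Y)_k$, with $k\geq1$. The initial form $\beta_0$ of $\beta$ is $\hgt$ if $\hgt\neq0$. If $\hgt=0$, it is linear in $t$ by Proposition \ref{propchoice}(2), and it does not vanish identically on $\{\bA X=0\}$. Put $\mathsf S=K[\eta,t,X,Y,C]$, and inside $\Proj\bigoplus_{k\ge0}\mathsf S_k$ consider
\[\mathsf P_1=\{\bA X=0\},\qquad \mathsf P_2=\mathsf P_1\cap\{\bN Y=0\},\qquad \mathsf Z=\mathsf P_2\cap\{\beta_0=0\}.\]

\emph{Vanishing.} The matrix $\bA(t)$ runs over all alternating matrices, so on $\PP(H)$ the map $t\mapsto\bA(t)X$ has constant rank $n-1$. Hence $\mathsf P_1=\Spec\Sym\mathcal E$ is a vector bundle. Here $\mathcal E$ is the sum of $\cO^{d+1}\oplus\cO(1)^{d+m}\oplus\cO(2)^d$ and of a bundle $\mathcal E_t$ with the resolution
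\[0\to\cO(-2)\to\cO(-1)^n\to\cO^r\to\mathcal E_t\to0 .\]
So $\mathcal E$ is $0$-regular in the sense of Castelnuovo--Mumford, and the kernel of $\cO^r\to\mathcal E_t$ is $1$-regular. Regularity is additive under tensor products of bundles \cite[Proposition 1.8.9]{Laz}. Thus $\mathcal E^{\otimes j}$ is $0$-regular, and it is the quotient of the $j$-th tensor power of the ambient split bundle by a $1$-regular bundle. The same holds for symmetric powers, which are direct summands. Therefore on $\mathsf P_1$:
\begin{equation}\label{eqvan}
H^i(\cO(k))=0\ \text{ for } i\geq1,\ k\geq-i;\qquad \mathsf S_k\to H^0(\cO(k))\text{ is onto for }k\geq0 .
\end{equation}

By Proposition \ref{propchoice}(1), $\mathsf P_2$ is locally the product of a smooth variety and $\Spec K[N,Y]/(NY)$. So it is integral, and it is cut out by a regular sequence of sections of $\cO(-1)$. The exact sequences $0\to\cO(k+1)\to\cO(k)\to\cdots$ show that \eqref{eqvan} holds on $\mathsf P_2$. The section $\beta_0$ of $\cO(2)$ is not zero on $\mathsf P_2$. From $0\to\cO(k-2)\to\cO(k)\to\cO_{\mathsf Z}(k)\to0$ we get
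\[H^1(\mathsf Z,\cO)=0,\qquad \mathsf S_k\to H^0(\mathsf Z,\cO(k))\text{ is onto for }k\geq1 .\]

\emph{Passing to $Z_0$.} By Propositions \ref{propZ} and \ref{propQ}, $Z_0$ is defined at each point of $Q$ by equations whose initial forms are a regular sequence defining $\mathsf Z$. So the graded sheaf of $\cO_{Z_0}$ for our filtration is $\cO_{\mathsf Z}$, and its piece of order zero is $\cO_Q$. By the theorem on formal functions and successive approximation, $\cS_k\to H^0(Z_0,\cO(k))$ is onto for $k\geq1$.

Hence $H^0(Z_0,\cO(k))\otimes K$ is a quotient of the part of degree $k$ of $K[X]/(\hgt)$. This space maps isomorphically onto $H^0(Q,\cO(k))$, because $Q$ is not empty and $k\geq1$. This proves the last assertion of the lemma. The vanishing of $H^1(\mathsf Z,\cO)$ shows in the same way that $\Pic(Z_0)$ injects into $\Pic(Q)$. The Picard group of a quadric or of a projective space is torsion free.

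\emph{The dualizing sheaf.} That of $P$ is $\cO(-n+(d+m)+2d)$. The equations $\mathsf f,\mathsf g,\beta$ give a surjection from $\cO(-1)^n\oplus\cO(1)^m\oplus\cO(-2)$ onto the conormal bundle of $Z_0$, and the kernel is a line bundle. The element $\sum X_k\mathsf f_k$ has order at least $2$, since $\bA$ is alternating. So it is locally a combination of the equations in which the $\mathsf f_k$ have coefficients of positive order. On $Q$, the kernel therefore projects isomorphically onto the line of $\cO(-1)^n$ spanned by $X$, and it is $\cO(-2)$. By adjunction, the dualizing sheaf of $Z_0$ is
\[\cO\bigl((-n+3d+m)+(n-m+2)-2\bigr)=\cO(3d).\]
This completes the proof of Lemma \ref{lemcoh}.

\end{document}
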